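\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[most]{tcolorbox}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\mcmi}{\textup{MC-MI}}
\newcommand{\pathlp}{\textsf{Path-LP}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\newtcolorbox{resultbox}{colback=gray!6,colframe=gray!40,boxrule=0.5pt}

\title{A Polynomial-Time Polylogarithmic Approximation for\\
Multi-Criteria Assignment and Matroid Intersection}
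\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the min-max assignment problem, the edges of a bipartite graph carry $\ell$
nonnegative cost functions, and we seek a perfect matching whose largest cost
is as small as possible. The problem is hard to approximate within
$O(\log^{1-\varepsilon}\ell)$, while the standard upper bound is the factor
$\ell$ obtained by adding up the cost functions. Even for the special case of
directed $s$--$t$ paths, known polylogarithmic approximations take
quasi-polynomial time.

We give a randomized polynomial-time $O(\log^{13}n\,\log\ell)$-approximation
algorithm for instances with $n$ edges. The guarantee holds more generally for
the intersection of two arbitrary matroids on $n$ elements. It also extends to
directed $s$--$t$ paths, arborescences, and $k$-arc-connected spanning
subdigraphs. The algorithm augments one element at a time and analyzes all
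augmentations jointly, as Taziki and Vakilian recently did for undirected edge
connectivity. Each augmenting path is drawn from a strengthened flow relaxation
by a random walk that carries a random drift at every level of a hierarchical
decomposition.
\end{abstract}

\section{Introduction}

A decision must often be fixed before its costs are known, or be accepted by
several parties who price it differently. An assignment of workers to jobs, for
example, may be evaluated under many scenarios for the processing times. Given
a feasible family $\mathcal F$ and additive nonnegative cost functions
$c_1,\dots,c_\ell$, the \emph{min-max} or \emph{multi-criteria} problem is
\[
  \min_{F\in\mathcal F}\ \max_{i\in[\ell]}\ c_i(F).
\]
Spanning trees, paths, and assignments are the basic test cases for this
model~\cite{KY97,ABV09,KZ16}. For each of them, minimizing the aggregate cost
$\sum_i c_i$ gives an $\ell$-approximation.

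For undirected spanning structures, much better guarantees are known.
Logarithmic approximations exist for spanning trees~\cite{CVZ10}, and Taziki
and Vakilian~\cite{TV26} recently obtained $O(\log\ell)$ for connectivity
augmentation and $O(\log k\log\ell)$ for $k$-edge-connected spanning subgraphs.
Assignments have been more resistant. Two perfect matchings can differ in a
single long alternating cycle, so a rounding algorithm may have to take many
edges together. Kasperski and Zieli\'nski~\cite{KZ09} proved
$\log^{1-\varepsilon}\ell$ hardness in 2009, and their survey~\cite{KZ16}
records the gap between this bound and the factor $\ell$. To our knowledge, no
polylogarithmic approximation has been published. This leads to the following
question.
\begin{quote}
\emph{Does min-max assignment admit a polylogarithmic approximation in
polynomial time?}
\end{quote}
We show that it does, and that the same holds for matroid intersection.

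\subsection{Our Results}

In \emph{multi-criteria matroid intersection} (\mcmi), we are given two
matroids on a common ground set of $n$ elements, through independence oracles,
and $\ell\ge2$ nonnegative cost functions. The feasible solutions are the
common independent sets of maximum cardinality. Assignment is the case of two
partition matroids.

\begin{resultbox}
\textbf{Result 1 (Assignment and matroid intersection;
Theorem~\ref{thm:main}).}
\mcmi, and in particular min-max assignment, has a randomized polynomial-time
algorithm whose expected cost is $O(\log^{13}n\,\log\ell)\cdot\opt$.
\end{resultbox}

The output is always feasible; for assignment it is a perfect matching. By the
hardness result of~\cite{KZ09}, a polylogarithmic factor is unavoidable. The
method also applies to directed network design.

\begin{resultbox}
\textbf{Result 2 (Directed paths and directed connectivity;
Theorem~\ref{thm:directed}).}
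In digraphs with $n$ arcs, the same guarantee holds in polynomial time for
multi-criteria $s$--$t$ paths, spanning arborescences, and $k$-arc-connected
spanning subdigraphs for every $k$.
\end{resultbox}

We have not optimized the exponent $13$. We do not know whether the dependence
on $n$ can be removed, and our proof does not cover perfect matchings in
nonbipartite graphs.

\subsection{Related Work}

\paragraph{Multi-criteria matchings and matroids.}
Chekuri, Vondr\'ak, and Zenklusen gave a rounding scheme with Chernoff-type
bounds for one matroid~\cite{CVZ10}. Their extension to matchings and matroid
intersection~\cite{CVZ11} gives up a small fraction of the solution in exchange
for concentration. Grandoni, Ravi, Singh, and Zenklusen~\cite{GRSZ14} gave
approximation schemes for matchings with a constant number of budgets. These
matching algorithms may leave vertices unmatched, which is not allowed here.

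\paragraph{Paths with vector costs.}
Kasperski and Zieli\'nski~\cite{KZ18} gave a polynomial-time
$\widetilde O(\sqrt n)$-approximation for min-max shortest path. Li, Xu, and
Zhang~\cite{LXZ24} achieved $O(\log n\log\ell)$ in quasi-polynomial time, and
in polynomial time for bounded treewidth. Makarychev, Ovsiankin, and
Tani~\cite{MOT24} proved related results for $\ell_p$ objectives. Carlson,
Makarychev, and Mosenzon~\cite{CMM26} showed $\widetilde\Omega(\log^2n)$
hardness. Our ratio for paths is larger than that of~\cite{LXZ24}, but our
running time is polynomial on all digraphs. Their relaxation bounds the
conditional cost of each node of a decomposition tree. Ours imposes a
constraint of the same kind on every vertex set.

\paragraph{Hierarchies and random walks.}
We use R\"acke's hierarchical decomposition~\cite{Rac02} in the polynomial-time
form of~\cite{BKR03}. The drifts are chosen by a variant of the cut-matching
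game~\cite{KRV09,OSVV08}, analyzed with matrix multiplicative
weights~\cite{AK16}. Giving a walk memory so that it moves faster is the idea
of lifted Markov chains~\cite{CLP99}. The analysis borrows Stampacchia's
truncation method~\cite{Sta65} and Khas'minskii's observation~\cite{Kha59} that
a uniform bound on the expected remaining cost implies an exponential tail.

\section{Our Techniques}

We start from the scheme of Taziki and Vakilian~\cite{TV26}. They escape an
integrality gap by bounding the cost of individual links, and they round with
the help of trees that encode the relevant cuts. They then raise connectivity
one unit at a time. The fractional costs of the phases form a harmonic series,
and a joint analysis pays the additive rounding error only once. We carry this
scheme over to augmenting paths, where the rounding step needs a new argument.

\paragraph{From common independent sets to paths
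(Section~\ref{sec:reduction}).}
Scale the costs so that $\opt\le1$. If the current common independent set is
$d$ elements short, the optimum contains $d$ disjoint augmenting paths. Their
average is a unit flow of cost at most $1/d$ under every criterion. The total
fractional cost of all phases is therefore $O(\log n)$.

\paragraph{From bounded arcs to bounded regions
(Section~\ref{sec:reduction}).}
For paths, bounding the cost of single arcs does not remove the integrality
gap. We require instead that the fractional cost incurred in any vertex set $U$
that avoids the sink is at most the flow leaving $U$. Thus one visit to $U$
costs at most $1$ on average. These constraints can be separated by minimum cut
computations.

\paragraph{A random walk with drift (Sections~\ref{sec:walk}
and~\ref{sec:drifts}).}
A walk that simply follows the flow can still spend a long time in a costly
region, because it reaches the exits only by diffusion. We therefore build a
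tree of well-connected clusters. Occasionally the walk selects a cluster that
contains its position and follows a perturbed flow $y+g$ there instead of the
original flow $y$. These episodes can be nested. The \emph{drifts} $g$ come in
opposite pairs, so the average use of every arc is unchanged. Since
$|g|\le y/2$, the walk always respects arc directions, although $g$ is found in
the underlying undirected graph. We choose the drifts so that the starting and
ending points of the episodes form an expander on each cluster.

\paragraph{Why the remaining cost is small (Sections~\ref{sec:remaining}
and~\ref{sec:approx}).}
Let $\varphi$ be the expected cost that the walk has yet to pay. An energy
estimate shows that $\varphi$ varies little across episodes unless much cost is
incurred where $\varphi$ is large. Expansion and the region constraints then
force the cost incurred above a given level of $\varphi$ to decay geometrically
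with the level. Hence $\varphi$ is polylogarithmic in every state. At any
moment, this bound is needed only for the current phase, since later phases are
covered by the harmonic series.

\section{Preliminaries}

\paragraph{Notation.}
Logarithms are natural unless a base is shown. For a function $w$ and a set
$S$, let $w(S)=\sum_{a\in S}w(a)$. The arcs leaving and entering a vertex set
$U$ are denoted by $\delta^+(U)$ and $\delta^-(U)$. An arc is \emph{inside} $U$
if both its ends lie in $U$. For a real-valued function $g$ on arcs, let
$\dv g(v)=g(\delta^+(v))-g(\delta^-(v))$.

\paragraph{Exchange digraphs.}
Let $I$ be independent in both matroids $(E,\mathcal I_1)$ and
$(E,\mathcal I_2)$. The digraph $D_I$ has vertex set $E\cup\{s,t\}$. For
$a\in I$ and $b\in E\setminus I$, it has the arc $sb$ if $I+b\in\mathcal I_1$,
the arc $bt$ if $I+b\in\mathcal I_2$, the arc $ab$ if $I-a+b\in\mathcal I_1$,
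and the arc $ba$ if $I-a+b\in\mathcal I_2$. We use two standard
facts~\cite[Chapters 39 and 41]{Sch03}.
\begin{enumerate}
\item[(M1)] If $P$ is the set of inner vertices of a shortest $s$--$t$ path in
$D_I$, then $I\triangle P$ is a common independent set of size $|I|+1$.
\item[(M2)] If $J,J'$ are independent sets of equal size in a matroid, there is
a bijection $\pi:J\setminus J'\to J'\setminus J$ such that $J-a+\pi(a)$ is
independent for every $a\in J\setminus J'$.
\end{enumerate}

\paragraph{Hierarchical decompositions.}
Consider an undirected multigraph on $V$ with capacities $y$. For $v\in U$, let
$b_U(v)$ be the total capacity of the edges between $v$ and $V\setminus U$, and
let $b_U(v)=0$ for $v\notin U$. Write $b(U)=b_U(U)$.

\begin{theorem}[\cite{BKR03}]\label{thm:hierarchy}
Suppose the graph is connected, has $n$ vertices, and has polynomially bounded
positive integer capacities. In polynomial time one can compute a laminar
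family of \emph{clusters}, containing $V$ and all singletons, with the
following properties. Each vertex lies in at most $h=O(\log n)$ nonsingleton
clusters. For a nonsingleton cluster $C$, let $w_C=\sum_D b_D$, where $D$
ranges over the children of $C$. Then the demands $w_C(u)w_C(v)/w_C(C)$, for
$u,v\in C$, can be routed simultaneously inside $C$ with congestion
$O(\log^3n)$.
\end{theorem}

Note that $b_C\le w_C$. The routing implies that the capacity between any
$S\subseteq C$ and $C\setminus S$ is at least
$\min\{w_C(S),w_C(C\setminus S)\}/\alpha$, for some
$1\le\alpha=O(\log^3n)$. Fix an orientation of the edges. The max-flow min-cut
theorem then gives the following.
\begin{enumerate}
\item[(H)] If $q:C\to\R$ satisfies $q(C)=0$ and $|q|\le w_C$, one can compute a
signed flow $g$ inside $C$ with $\dv g=q$ and $|g|\le\alpha y$.
\end{enumerate}
For $f:C\to\R$, let $\Var_C(f)=\min_{\mu\in\R}\sum_v w_C(v)(f(v)-\mu)^2$. The
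minimum is attained at the $w_C$-weighted mean.

\paragraph{Markov chains.}
A positive circulation on a finite strongly connected digraph defines a Markov
chain, which chooses each outgoing transition with probability proportional to
its value. We call this value the \emph{flux} of the transition. The total flux
$m(z)$ leaving a state $z$ is an invariant measure. For a nonempty set $A$ of
states, an \emph{excursion} starts in $A$ and runs until the next visit to $A$.
Let $P_A(z,z')$ be the probability that an excursion from $z$ ends at $z'$. We
use the following standard facts (see~\cite{AF02}).
\begin{enumerate}
\item[(K1)] The restriction of $m$ to $A$ is invariant for $P_A$.
\item[(K2)] The flux of any transition equals
$\sum_{z\in A}m(z)\,\E[\text{number of its uses in an excursion from }z]$.
\end{enumerate}

\section{Reducing \mcmi{} to Directed Paths}\label{sec:reduction}

Consider a digraph on $V$ without parallel arcs, with terminals $s,t$, no arcs
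leaving $t$, and arc costs $c_1,\dots,c_\ell$. For $0<Z\le1$, we use the
following feasibility program.
\[
\boxed{\pathlp(Z)\qquad
\begin{aligned}
&x\text{ is a unit $s$--$t$ flow},\quad 0\le x\le1,\\
&\textstyle\sum_e c_i(e)x_e\le Z &&\forall i\in[\ell],\\
&\textstyle\sum_{v\in U}\sum_{e\in\delta^+(v)}c_i(e)x_e\le x(\delta^+(U))
 &&\forall i\in[\ell],\ U\subseteq V\setminus\{t\}.
\end{aligned}}
\]
We call the last family the \emph{region constraints}. For fixed $i$, they say
that a supply of $\sum_{e\in\delta^+(v)}c_i(e)x_e$ at each vertex $v$ can be
sent to $t$ within the capacities $x$. A minimum cut computation separates
them, so the program can be solved in polynomial time.

\begin{remark}
The region constraints are needed even if all costs are at most $1$. Take
$\ell\ge3$ internally disjoint $s$--$t$ paths with $\ell$ arcs each. The arcs
of path $i$ cost $1$ under criterion $i$ and $0$ otherwise. The uniform flow
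has cost $1$ under every criterion, whereas each path has maximum cost $\ell$.
The interior of any one path violates a region constraint.
\end{remark}

\begin{theorem}\label{thm:reduction}
Let $I$ and $O$ be common independent sets with $d=|O|-|I|\ge1$ and
$c_i(O)\le1$ for all $i$. In $D_I$, give each arc entering an element
$b\notin I$ the costs $c_i(b)$, and give all other arcs cost zero. Then:
\begin{enumerate}
\item $\pathlp(1/d)$ is feasible on $D_I$.
\item Given an $s$--$t$ walk in $D_I$ that visits the elements $W\subseteq E$,
one can find in polynomial time a common independent set of size $|I|+1$
contained in $I\cup W$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first recall why $D_I$ has $d$ disjoint paths within $I\triangle O$, as
shown by Cunningham~\cite{Cun86}. For $j\in\{1,2\}$, choose
$S_j\subseteq O\setminus I$ with $|S_j|=d$ and $I\cup S_j\in\mathcal I_j$.
Applying (M2) to $I\cup S_j$ and $O$ gives a bijection
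$\pi_j:I\setminus O\to O\setminus(I\cup S_j)$ with
$I-a+\pi_j(a)\in\mathcal I_j$. Take the arcs from $s$ to $S_1$, the arcs from
$S_2$ to $t$, and the arcs $a\pi_1(a)$ and $\pi_2(a)a$ for
$a\in I\setminus O$. Each element of $I\triangle O$ has exactly one entering
and one leaving arc among these. They therefore contain $d$ internally disjoint
$s$--$t$ paths.

Together these paths cost at most $c_i(O)\le1$ under criterion $i$. Each of
them satisfies the region constraints, because a path that visits
$U\not\ni t$ must leave $U$. Their average is thus feasible for
$\pathlp(1/d)$.

For the second statement, restrict both matroids to $I\cup W$. The restricted
exchange digraph still contains the walk, so (M1) applies.
\end{proof}

\section{Rounding a Fractional Path}\label{sec:rounding}

This section proves the following rounding theorem. The walk it produces may
use auxiliary \emph{dummy} arcs of cost zero, but it rarely does so.

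\begin{theorem}\label{thm:rounding}
Let $x$ be feasible for $\pathlp(Z)$ on a digraph with $n\ge3$ vertices and
costs in $\{0\}\cup[1/n,1]$. In expected polynomial time, one can construct an
implicitly represented Markov chain that traces a walk from $s$, stops on
reaching $t$, and has the following properties.
\begin{enumerate}
\item Each transition traverses at most one arc and can be simulated in
polynomial time. The expected number of transitions is polynomial.
\item The walk uses a dummy arc with probability at most $1/(25n)$.
\item Its expected cost under each criterion is at most $4Z$.
\item From every state, the expected remaining cost under each criterion is at
most $\Phi_0=O(\log^{13}n)$.
\end{enumerate}
The first three properties always hold. The fourth holds with probability at
least $1-1/(25n)$ over the construction.
\end{theorem}

\subsection{Constructing the Walk}\label{sec:walk}

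\paragraph{Preprocessing.}
Let $\theta=1/(100n^3)$. By integrality of flows, we can round each $x_e$ up or
down to a multiple of $\theta$ while keeping a unit flow. Declare every arc
with $x_e<\theta$ to be a dummy arc and set its costs to zero. Add a further
dummy arc of value $\theta$ for every ordered pair of distinct vertices, and a
zero-cost return arc $ts$ of value $1$. Delete arcs of value zero, and call the
resulting circulation $y$.

The dummy arcs have total value at most $2n^2\theta$. Every arc of positive
cost has $\theta\le y_e\le2x_e$, and $y(\delta^+(U))\ge x(\delta^+(U))$ for all
$U$. Apply Theorem~\ref{thm:hierarchy} to the underlying undirected multigraph
with capacities $y/\theta$. From now on, $b$ and $w$ are measured with respect
to $y$. Since $y$ is a circulation, $b(U)=2y(\delta^+(U))$. The region
constraints therefore give
\begin{equation}\label{eq:region}
 \sum_{v\in U}\sum_{e\in\delta^+(v)}c_i(e)y_e\le b(U)
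 \qquad\text{for all }i\in[\ell]\text{ and }U\not\ni t.
\end{equation}
The dummy arcs also ensure that $w_C(v)\ge\theta$ for every nonsingleton
cluster $C$ and every $v\in C$.

\paragraph{Drifts.}
Let $C$ be a nonsingleton cluster. For $v\in C$, write
$b_C(v)=\mathrm{in}_C(v)+\mathrm{out}_C(v)$, separating the arcs that enter $C$
from those that leave it. Let $y|_C$ be the restriction of $y$ to the arcs
inside $C$. Then $\dv(y|_C)=\mathrm{in}_C-\mathrm{out}_C$.

\begin{definition}
A \emph{drift} on $C$ is a signed flow $g$ inside $C$ with $|g|\le y/2$ and
$|\dv g|\le w_C/2$. Its start and stop measures are
\[
 \mathrm{start}_{C,g}=\mathrm{in}_C+w_C+\dv g,
 \qquad \mathrm{stop}_C=\mathrm{out}_C+w_C.
\]
\end{definition}

Both measures are positive on $C$, and
\begin{equation}\label{eq:div}
 \dv(y|_C+g)=\mathrm{start}_{C,g}-\mathrm{stop}_C.
\end{equation}
Each nonsingleton cluster $C$ receives a multiset $\G_C$ of $2T$ drifts,
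consisting of $T=O(\log^8n)$ pairs $g,-g$. We choose them in
Section~\ref{sec:drifts}. Everything in the present subsection holds for any
such choice.

\paragraph{States and transitions.}
A \emph{stack} is a sequence $\sigma=((C_1,g_1),\dots,(C_p,g_p))$ with $p\ge0$,
nonsingleton clusters $C_1\supsetneq\dots\supsetneq C_p$, and
$g_j\in\G_{C_j}$. Repeated members of a multiset are treated as distinct. For
$p\ge1$, let $C_\sigma=C_p$ and $f_\sigma=y|_{C_p}+g_p$, and let $\sigma^-$ be
$\sigma$ without its last entry. For the empty stack, let $C_\varnothing=V$ and
$f_\varnothing=y$. Set
\[
 \varepsilon=\frac1{4h},\qquad
 \omega(\sigma)=\Bigl(\frac{\varepsilon}{2T}\Bigr)^p .
\]
A nonsingleton cluster $C$ is \emph{available} in $\sigma$ if
$\sigma=\varnothing$ or $C\subsetneq C_\sigma$. Let $k_\sigma(e)\le h$ be the
number of available clusters that contain both ends of $e$. A stack
\emph{extends} each of its prefixes, including itself.

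The states are the pairs $(\sigma,v)$ with $v\in C_\sigma$, and we call $v$ the
\emph{position}. There are three kinds of transitions. In the last two,
$\sigma'$ is obtained from $\sigma$ by appending $(C,g)$, and $v\in C$.
\begin{itemize}
\item A \emph{move} along an arc $e=uv$ inside $C_\sigma$ goes from
$(\sigma,u)$ to $(\sigma,v)$. Its flux is
$\omega(\sigma)\bigl(f_\sigma(e)-\varepsilon k_\sigma(e)y_e\bigr)$, which is at
least $\omega(\sigma)y_e/4$.
\item A \emph{push} goes from $(\sigma,v)$ to $(\sigma',v)$ with flux
$\omega(\sigma')\,\mathrm{start}_{C,g}(v)$.
\item A \emph{pop} goes from $(\sigma',v)$ to $(\sigma,v)$ with flux
$\omega(\sigma')\,\mathrm{stop}_C(v)$.
\end{itemize}
Only moves incur cost.

\begin{claim}\label{clm:flux}
The fluxes form a positive circulation on a strongly connected digraph.
Moreover, the following hold for every stack $\sigma$.
\begin{enumerate}
\item For each arc $e$ inside $C_\sigma$, the moves along $e$ in all extensions
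of $\sigma$ have total flux $\omega(\sigma)f_\sigma(e)$.
\item The states whose stacks extend $\sigma$ have total outgoing flux at most
$\omega(\sigma)n^{O(1)}$.
\end{enumerate}
\end{claim}

\begin{proof}
Pushes and pops connect $(\sigma,v)$ with $(\varnothing,v)$ in both directions.
Dummy arcs connect all states with the empty stack. This proves strong
connectivity.

Next, consider the net flux leaving $(\sigma,v)$, divided by $\omega(\sigma)$.
The moves contribute $\dv f_\sigma(v)-\varepsilon\sum_C\dv(y|_C)(v)$, where $C$
ranges over the available clusters containing $v$. The drifts in $\G_C$ sum to
zero. By~\eqref{eq:div}, the pushes and pops of such a cluster $C$ therefore
contribute $\varepsilon\dv(y|_C)(v)$. If $\sigma\ne\varnothing$, the push and
pop of its last entry contribute $-\dv f_\sigma(v)$. If $\sigma=\varnothing$,
then $\dv f_\sigma=0$. In both cases the sum is zero.

We prove the first item by induction from longer stacks to shorter ones.
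Consider an available cluster $C$ containing both ends of $e$. The extensions
whose next entry has cluster $C$ contribute
\[
 \sum_{g\in\G_C}\omega(\sigma)\frac{\varepsilon}{2T}\bigl(y_e+g(e)\bigr)
 =\omega(\sigma)\varepsilon y_e .
\]
There are $k_\sigma(e)$ such clusters. Adding the move in $\sigma$ itself gives
$\omega(\sigma)f_\sigma(e)$.

For the second item, the moves are bounded by the first item. For a fixed
cluster $C$, the extensions of $\sigma$ whose last cluster is $C$ have total
weight at most $\omega(\sigma)(1+\varepsilon)^h\le2\omega(\sigma)$. Also,
$\mathrm{start}_{C,g}+\mathrm{stop}_C\le4w_C$. Summing over the at most $n$
nonsingleton clusters bounds the pushes and pops.
\end{proof}

\subsection{Choosing the Drifts}\label{sec:drifts}

An \emph{episode} of $(C,g)$ starts when this entry is pushed and ends when it
is popped. Here, and in the energy estimates below, we let the chain continue
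through $t$. Define
\[
 K_{C,g}(u,v)=\mathrm{start}_{C,g}(u)\cdot
 \Pr[\text{an episode of $(C,g)$ started at $u$ ends at $v$}].
\]
This matrix does not depend on the earlier entries of the stack. Apart from
$g$, it depends only on the drifts of proper subclusters of $C$. Its row sums
are $\mathrm{start}_{C,g}$. Its column sums are $\mathrm{stop}_C$, by (K2)
applied to the pops, with $A$ the set of states whose stack does not begin with
$(C,g)$.

\begin{lemma}\label{lem:drifts}
There is $\gamma=\Omega(\log^{-7}n)$ such that the drifts can be chosen in
expected polynomial time with the following guarantee. With probability at
least $1-1/(25n)$, every nonsingleton cluster $C$ and every $f:C\to\R$ satisfy
\begin{equation}\label{eq:poincare}
 \frac1{2T}\sum_{g\in\G_C}\sum_{u,v\in C}K_{C,g}(u,v)\bigl(f(u)-f(v)\bigr)^2
 \ge\gamma\Var_C(f).
\end{equation}
\end{lemma}

\begin{proof}
We process the clusters from the bottom up. Fix $C$ and write $w=w_C$. For a
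drift $g$, let $K=(K_{C,g}+K_{C,-g})/2$ and
$\mathcal D_g(f)=\sum_{u,v}K(u,v)(f(u)-f(v))^2$. The row sum and column sum of
$K$ at $v$ add up to
\begin{equation}\label{eq:marginals}
 b_C(v)+2w(v)\le3w(v).
\end{equation}

\emph{One test function.}
Given $f$, we find a drift with
\begin{equation}\label{eq:onetest}
 \mathcal D_g(f)\ge\frac{\Var_C(f)}{24\alpha^2}.
\end{equation}
Shift $f$ so that $0$ is a $w$-weighted median, and let
$S=\sum_vw(v)f(v)^2\ge\Var_C(f)$. By the choice of the median, there is
$\chi:C\to[-1,1]$ with $\sum_vw(v)\chi(v)=0$ that equals the sign of $f$
wherever $f\ne0$. By (H), there is a drift $g$ with $\dv g=w\chi/(2\alpha)$.

Let $F=f|f|$. The row and column sums of $K_{C,\pm g}$ give
\[
 \sum_{u,v}K_{C,\pm g}(u,v)\bigl(F(u)-F(v)\bigr)
 =\sum_v(\mathrm{in}_C-\mathrm{out}_C)(v)F(v)\pm\frac S{2\alpha}.
\]
Subtract the two identities and use
$|F(u)-F(v)|\le|f(u)-f(v)|(|f(u)|+|f(v)|)$. By the Cauchy--Schwarz inequality
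and~\eqref{eq:marginals},
\[
 \frac S{2\alpha}\le\sum_{u,v}K(u,v)|F(u)-F(v)|
 \le\sqrt{\mathcal D_g(f)\cdot6S}.
\]
This proves~\eqref{eq:onetest}.

\emph{All test functions.}
We work in the space of functions on $C$ with $w$-weighted mean zero, under the
inner product $\langle f,f'\rangle=\sum_vw(v)f(v)f'(v)$. There
$\|f\|^2=\Var_C(f)$. Write $\mathcal D_g(f)=\langle f,L_gf\rangle$ with $L_g$
self-adjoint. By~\eqref{eq:marginals}, $0\preceq L_g\preceq6\,\mathrm{Id}$. Set
\[
 \gamma_0=\frac1{480\alpha^2\log(2n)},\qquad
 T=\Bigl\lceil\frac{64\log n}{\gamma_0}\Bigr\rceil .
\]
In round $j=1,\dots,T$ we choose a drift $g_j$ and compute an estimate
$\widehat L_j\succeq0$ with $\|\widehat L_j-L_{g_j}\|\le\gamma_0/8$. Let
\[
 W_j=\exp\Bigl(-\tfrac18\sum_{j'<j}\widehat L_{j'}\Bigr),
 \qquad X_j=\frac{W_j}{\Tr W_j}.
\]

To choose $g_j$, draw a centered Gaussian vector $f$ with covariance operator
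$X_j$, and let $s_{uv}=\E(f(u)-f(v))^2$. We have $\E\|f\|^2=1$ and
$\E\|f\|^4\le3$. The Paley--Zygmund inequality gives $\|f\|^2\ge1/2$ with
probability at least $1/12$. Except with probability
$2n^2(2n)^{-5}<1/100$, we also have
\[
 (f(u)-f(v))^2\le10\log(2n)\,s_{uv}\qquad\text{for all }u,v.
\]
Resample until both events hold, and let $g_j$ satisfy~\eqref{eq:onetest} for
this $f$. With $K$ the matrix belonging to $g_j$,
\[
 \Tr(X_jL_{g_j})=\sum_{u,v}K(u,v)s_{uv}
 \ge\frac{\mathcal D_{g_j}(f)}{10\log(2n)}\ge\gamma_0.
\]
Hence $\Tr(X_j\widehat L_j)\ge7\gamma_0/8$.

Since $e^{-a}\le1-0.63a$ on $[0,1]$, the Golden--Thompson inequality gives
\[
 \Tr W_{j+1}\le\Tr W_j\cdot\Bigl(1-\tfrac{0.63}8\Tr(X_j\widehat L_j)\Bigr)
 \le\Tr W_j\cdot e^{-0.55\gamma_0/8}.
\]
As $\Tr W_1\le n$, the smallest eigenvalue of $\frac1T\sum_j\widehat L_j$ is at
least $0.55\gamma_0-8(\log n)/T\ge0.42\gamma_0$. The smallest eigenvalue of
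$\frac1T\sum_jL_{g_j}$ is therefore at least $0.29\gamma_0$. Thus
$\G_C=\{\pm g_1,\dots,\pm g_T\}$ satisfies~\eqref{eq:poincare} with
$\gamma=\gamma_0/4$.

\emph{Running time.}
All values of $w$ lie between $\theta$ and $n^{O(1)}$. To obtain
$\widehat L_j$, it therefore suffices to estimate the entries of
$K_{C,\pm g_j}$ by nonnegative numbers with inverse polynomial error. We do
this by simulating episodes from the normalized start measure. By (K2) and
Claim~\ref{clm:flux}, such an episode has polynomial expected length. By
Hoeffding's inequality, polynomially many samples make all estimates, for all
clusters, accurate with probability at least $1-1/(25n)$. The slack in the
constants absorbs inverse polynomial numerical errors in the matrix
exponentials and Gaussian samples.
\end{proof}

\subsection{Bounding the Remaining Cost}\label{sec:remaining}

Assume~\eqref{eq:poincare} and fix a criterion $i$. For a state $z$, let $c(z)$
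be the expected $c_i$-cost of the next transition. Let $\varphi(z)$ be the
expected $c_i$-cost paid from $z$ until the position is $t$, and let
$\Phi=\max_z\varphi(z)$. States with position $t$ have $\varphi=0$. For a level
$\tau\ge0$, define
\[
 \psi=\max\{\varphi-\tau,0\},\qquad
 \Vol(\tau)=\sum_{z:\,\varphi(z)>\tau}m(z)c(z).
\]
We write $\psi_\sigma(v)=\psi(\sigma,v)$. If $\varphi(z)>\tau$, then
$\varphi(z)=c(z)+\E[\varphi(z')]$, where $z'$ is the next state. Consequently,
every state satisfies
\begin{equation}\label{eq:subharmonic}
 \psi(z)\le c(z)\mathbf 1_{\{\varphi(z)>\tau\}}+\E[\psi(z')].
\end{equation}

Our first claim bounds the variation of $\psi$ across pops and across whole
episodes.

\begin{claim}\label{clm:energy}
We have
\begin{align}
 \sum_{\sigma\ne\varnothing}\omega(\sigma)\sum_{v\in C_\sigma}
 w_{C_\sigma}(v)\bigl(\psi_\sigma(v)-\psi_{\sigma^-}(v)\bigr)^2
 &\le2\Phi\Vol(\tau),\label{eq:pop}\\
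 \sum_\sigma\omega(\sigma)\sum_{C\text{ available in }\sigma}
 \Var_C(\psi_\sigma)
 &\le\frac{8h^2}{\gamma}\,\Phi\Vol(\tau).\label{eq:var}
\end{align}
\end{claim}

\begin{proof}
Let $A$ be a nonempty set of states. Iterating~\eqref{eq:subharmonic} along an
excursion from $z\in A$ shows that $\psi(z)-(P_A\psi)(z)$ is at most the
expected cost that the excursion pays from states with $\varphi>\tau$. Using
(K1), then $0\le\psi\le\Phi$ and (K2), we obtain
\begin{equation}\label{eq:energy}
\begin{aligned}
 \sum_{z,z'\in A}m(z)P_A(z,z')\bigl(\psi(z)-\psi(z')\bigr)^2
 &=2\sum_{z\in A}m(z)\psi(z)\bigl(\psi(z)-(P_A\psi)(z)\bigr)\\
 &\le2\Phi\Vol(\tau).
\end{aligned}
\end{equation}
First let $A$ contain all states, and keep only the pops on the left. Since
$\mathrm{stop}_C\ge w_C$, this proves~\eqref{eq:pop}.

Now fix a depth $j$ in the cluster tree, and let $A$ be the set of states whose
stack has no cluster of depth $j$. Suppose $C$ has depth $j$ and is available
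in $\sigma$. Each episode of $C$ started from $\sigma$ is an excursion of $A$.
These episodes contribute
$\omega(\sigma)\frac{\varepsilon}{2T}\sum_{g\in\G_C}K_{C,g}(u,v)$ to the
coefficient of the pair $(\sigma,u),(\sigma,v)$ in~\eqref{eq:energy}.
By~\eqref{eq:poincare}, they contribute at least
$\omega(\sigma)\varepsilon\gamma\Var_C(\psi_\sigma)$ to its left side. Sum over
$\sigma$ and $C$, and then over the at most $h$ depths. Since
$\varepsilon=1/(4h)$, this proves~\eqref{eq:var}.
\end{proof}

The next claim is where the region constraints are used.

\begin{claim}\label{clm:chain}
Let $\Lambda=135h^3/\gamma$. Then
$\sum_zm(z)c(z)\psi(z)^2\le\Lambda\Phi\Vol(\tau)$.
\end{claim}

\begin{proof}
For clusters contained in $C_\sigma$, let $\beta_\sigma(D)$ be the
$b_D$-weighted mean of $\psi_\sigma$ when $D\ne V$, and let $\mu_\sigma(C)$ be
its $w_C$-weighted mean when $C$ is not a singleton. We consider three types of
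differences between these means:
\begin{enumerate}
\item[(a)] $\beta_\sigma(D)-\beta_{\sigma^-}(D)$, where $\sigma\ne\varnothing$
and $D$ is a child of $C_\sigma$;
\item[(b)] $\beta_\sigma(D)-\mu_\sigma(C)$, where $C$ is available in $\sigma$
and $D$ is a child of $C$;
\item[(c)] $\beta_\sigma(D)-\mu_\sigma(D)$, where $D\ne V$ is available in
$\sigma$.
\end{enumerate}
Each difference has \emph{label} $(\sigma,D)$ and \emph{weight}
$\omega(\sigma)b(D)$. Let $\mathcal E$ be the weighted sum of their squares.

\emph{Bounding $\mathcal E$.}
We apply Jensen's inequality to each $b_D$-weighted mean. Since the measures
$b_D$ of the children of $C$ add up to $w_C$, type (a) contributes at most the
left side of~\eqref{eq:pop}, and type (b) at most the left side
of~\eqref{eq:var}. Since $b_D\le w_D$, type (c) also contributes at most the
left side of~\eqref{eq:var}. Therefore
\begin{equation}\label{eq:E}
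 \mathcal E\le\frac{18h^2}{\gamma}\,\Phi\Vol(\tau).
\end{equation}

\emph{Telescoping along the tree.}
Fix a state $(\sigma,v)$ with $v\ne t$. We express $\psi_\sigma(v)$ as a signed
sum of differences by following the tree path from $\{v\}$ to $\{t\}$. We start
from $\psi_\sigma(v)=\beta_\sigma(\{v\})$. On the way up, the current quantity
is $\beta_\rho(D)$, where $\rho$ is a prefix of $\sigma$,
$v\in D\subsetneq C_\rho$, and $t\notin D$.

Let $C$ be the parent of $D$. If $C$ is not available in $\rho$, then
$\rho\ne\varnothing$ and $C=C_\rho$. In that case we use type (a) to replace
$\rho$ by $\rho^-$, in which $C$ is available. We then pass to $\mu_\rho(C)$ by
type (b). If $t\notin C$, we pass to $\beta_\rho(C)$ by type (c) and continue
upward. If $t\in C$, we keep $\rho$ fixed and descend through the clusters
containing $t$, alternating types (b) and (c). We end at
$\beta_\rho(\{t\})=\psi_\rho(t)=0$.

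This uses at most $5h$ differences, all distinct. By the Cauchy--Schwarz
inequality, $\psi_\sigma(v)^2$ is at most $5h$ times the sum of their squares.

\emph{The load on one difference.}
Consider a difference with label $(\rho,D)$. Let $U=D$ if $t\notin D$, and let
$U=V\setminus D$ otherwise. Every state $z=(\sigma,v)$ that uses this
difference has $v\in U$, and its stack $\sigma$ extends $\rho$. The quantity
$m(z)c(z)$ is the sum of flux times cost over the moves leaving $z$. By
Claim~\ref{clm:flux}, the bound $f_\rho\le\frac32y$, and~\eqref{eq:region}, the
sum of $m(z)c(z)$ over these states is at most
\[
 \tfrac32\,\omega(\rho)\sum_{v\in U}\sum_{e\in\delta^+(v)}c_i(e)y_e
 \le\tfrac32\,\omega(\rho)b(U)=\tfrac32\,\omega(\rho)b(D).
\]
It follows that $\sum_zm(z)c(z)\psi(z)^2\le5h\cdot\frac32\,\mathcal E$.
Substituting~\eqref{eq:E} proves the claim.
\end{proof}

\begin{lemma}\label{lem:remaining}
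$\Phi=O(\log^{13}n)$.
\end{lemma}

\begin{proof}
Assume $\Phi>0$ and let $\Delta=\sqrt{2\Lambda\Phi}$. States with
$\varphi>\tau+\Delta$ have $\psi>\Delta$. Claim~\ref{clm:chain} thus gives
$\Delta^2\Vol(\tau+\Delta)\le\Lambda\Phi\Vol(\tau)$, that is,
\[
 \Vol(\tau+\Delta)\le\tfrac12\Vol(\tau)\qquad\text{for all }\tau\ge0.
\]
By Claim~\ref{clm:flux}, $\Vol(0)\le\sum_ec_i(e)y_e\le2$. Every move has flux
at least $(\varepsilon/2T)^h\theta/4$, and every positive cost is at least
$1/n$. A positive value of $\Vol$ is therefore at least
$(\varepsilon/2T)^h\theta/(4n)$. Hence $\Vol(R\Delta)=0$ for some
$R=O(\log n\log\log n)$.

At the level $\tau=R\Delta$, inequality~\eqref{eq:subharmonic} becomes
$\psi(z)\le\E[\psi(z')]$. The chain is irreducible, so $\psi$ is constant. It
vanishes at position $t$, and hence everywhere. Thus $\Phi\le R\Delta$, which
gives
\[
 \Phi\le2\Lambda R^2=O\bigl(\log^{12}n\,(\log\log n)^2\bigr).\qedhere
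\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Choose the drifts by Lemma~\ref{lem:drifts}, and run the chain from
$(\varnothing,s)$ until its position is $t$. We store only the current state.
It has polynomially many outgoing transitions, with explicitly given fluxes.

The move from $(\varnothing,t)$ to $(\varnothing,s)$ along the return arc has
flux at least $1-\varepsilon h=3/4$. Apply (K2) with $A$ the set of states at
position $t$. It shows that our walk uses each transition, in expectation, at
most twice its flux. By Claim~\ref{clm:flux} for the empty stack, the expected
number of transitions is polynomial, and each arc $e$ is traversed at most
$2y_e$ times in expectation. The expected cost is therefore at most $4Z$, and
the probability of using a dummy arc is at most $4n^2\theta=1/(25n)$. The
fourth property is Lemma~\ref{lem:remaining}, which applies to every criterion
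once~\eqref{eq:poincare} holds.
\end{proof}

\section{A Polylogarithmic Approximation for \mcmi}\label{sec:approx}

We now combine the reduction with the rounding theorem. Bounding the phases
separately would charge $\Phi_0$ once for each element of the solution. As
in~\cite{TV26}, we analyze them together and charge it once.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm for \mcmi{} on a ground set $E$
that always returns a feasible solution and has expected cost
$O(\log^{13}n\,\log\ell)\cdot\opt$, where $n=|E|+2$.
\end{theorem}

\begin{proof}
Use weighted matroid intersection to compute a feasible solution $I_0$ of
minimum aggregate cost $a=\sum_ic_i(I_0)$, and let $r=|I_0|$. Then
$a/\ell\le\opt\le a$, and $I_0$ is an $\ell$-approximation. We may assume
$a>0$.

\paragraph{Description of the algorithm.}
For each guess $B=a/2^j$ with $0\le j\le\lceil\log_2\ell\rceil$, divide all
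costs by $B$. Delete the elements that have a cost above $1$, and replace all
costs below $1/n$ by zero.

A \emph{run} starts with $I=\varnothing$ and has phases $d=r,r-1,\dots,1$. In
phase $d$, solve $\pathlp(1/d)$ on $D_I$, draw a walk using
Theorem~\ref{thm:rounding}, and enlarge $I$ using
Theorem~\ref{thm:reduction}. Abort the run if the program is infeasible or the
walk uses a dummy arc. Also abort it if its running time exceeds eight times
the polynomial bound on its expectation. We make $\lceil\log_2\ell\rceil$
independent runs for each guess, and return the best of $I_0$ and the results
of all completed runs.

\paragraph{Analysis of the approximation ratio.}
Consider a run with $\opt\le B\le2\opt$, and ignore the time limit for now. An
optimal solution survives the deletions and has scaled cost at most $1$. By
Theorem~\ref{thm:reduction}, the program is feasible in every phase, whatever
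happened earlier. The probability that some phase uses a dummy arc or violates
the fourth property of Theorem~\ref{thm:rounding} is at most $2/25$.

Fix a criterion $i$. Let $Y_i$ be the total $c_i$-cost of the walks, where we
stop counting as soon as a chain violating the fourth property is constructed.
At any moment, conditional on the entire history, the expected remaining
contribution to $Y_i$ is at most
\[
 \Gamma=\Phi_0+\sum_{d=1}^r\frac4d=O(\log^{13}n).
\]
The first term covers the current walk, and the second covers all walks that
have not started.

Each transition costs at most $1$. When the count first reaches
$j(2\Gamma+1)$, it must therefore grow by at least $2\Gamma$ more to reach
$(j+1)(2\Gamma+1)$. By Markov's inequality, this has conditional probability at
most $1/2$. Hence
\[
 \Pr[Y_i\ge j(2\Gamma+1)]\le2^{-j}\qquad\text{for all integers }j\ge0.
\]
Take $j=\lceil\log_2\ell\rceil+3$. By a union bound,
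$\max_iY_i=O(\Gamma\log\ell)$ except with probability $1/8$.

Every element of the final set was visited by a walk while it was outside $I$,
so its cost is included in the cost of the walks. Restoring the costs below
$1/n$ adds at most $1$. The time limit is exceeded with probability at most
$1/8$. Thus, with probability at least $1-2/25-1/8-1/8>1/2$, the run returns a
solution of original cost $O(\Gamma\log\ell)B$.

All runs for this guess fail with probability at most $1/\ell$, and in that
case the output still costs at most $\ell\cdot\opt$. The bound on the expected
cost follows.
\end{proof}

\begin{remark}
For every fixed $\varepsilon>0$, min-max assignment has no polynomial-time
$O(\log^{1-\varepsilon}\ell)$-approximation unless
$\mathsf{NP}\subseteq\mathsf{DTIME}(n^{\log^{O(1)}n})$~\cite{KZ09}. For
polynomially many criteria, the upper and lower bounds are now both
polylogarithmic. The optimal exponent remains open.
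\end{remark}

\section{Directed Paths and Directed Connectivity}

We finish with consequences for digraphs. The last of them is the directed
counterpart of the spanning subgraph problem studied in~\cite{TV26}.

\begin{theorem}\label{thm:directed}
In a digraph with $n$ arcs and $\ell$ nonnegative cost functions, the
multi-criteria $s$--$t$ path, spanning arborescence, and $k$-arc-connected
spanning subdigraph problems have randomized polynomial-time
$O(\log^{13}n\,\log\ell)$-approximation algorithms, in expectation.
\end{theorem}

\begin{proof}
For paths, delete the arcs entering $s$ or leaving $t$. Form a bipartite graph
with a left copy of every vertex except $t$ and a right copy of every vertex
except $s$. Each arc $uv$ joins the left copy of $u$ to the right copy of $v$
and keeps its costs. For $v\notin\{s,t\}$, join the two copies of $v$ at zero
cost. An $s$--$t$ path extends to a perfect matching with the same costs.
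Conversely, the arcs of a perfect matching form an $s$--$t$ path together with
cycles, which can be discarded. Theorem~\ref{thm:main} applies.

For the other two problems, fix a root. By theorems of
Edmonds~\cite[Chapter 53]{Sch03}, the unions of $k$ arc-disjoint spanning
out-arborescences are exactly the common independent sets of size $k(|V|-1)$ of
two matroids. One is the $k$-fold union of the graphic matroid. The other
allows in-degree $0$ at the root and at most $k$ elsewhere. For $k=1$,
Theorem~\ref{thm:main} gives the result for arborescences.

By Edmonds' branching theorem, a $k$-arc-connected spanning subdigraph contains
such a union, and also a union of $k$ arc-disjoint spanning in-arborescences.
Conversely, these two unions together form a $k$-arc-connected spanning
subdigraph. Applying Theorem~\ref{thm:main} to each of them loses only a
further factor of $2$.
\end{proof}

\section*{AI Disclosure}

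An AI system developed the proofs and wrote this manuscript. The arguments have
not been independently refereed.

\end{document}
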